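\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Semiclassical limit of the focusing Nonlinear Schr\"odinger Equation for all times: Gaussian and other bell-shaped initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

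\begin{document}
\maketitle

\noindent{\bf Abstract.} We study the semiclassical limit of the focusing Nonlinear Schr\"odinger Equation (NLS) for an infinite-dimensional class of initial data that contains $e^{-x^2}$ and $(1+x^2)^{-1}$. The data are fixed, and their scattering data are not modified. We prove that on every compact subset of the $x,t$ plane the solution is uniformly bounded and is locally asymptotic to finite-gap solutions of bounded genus, singular spectral curves being allowed. Its weak limits exist and obey the Whitham equations through all breaks. The soliton ensemble defined by the leading order scattering data has the same limiting mass density at all times. The proof is based on a difference equation in the spectral parameter, whose step is given by the complexified Abel transform of the initial data.

\section{Introduction}

The focusing NLS
\begin{equation}\label{nls}
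i\e q_t+\tfrac12\e^2q_{xx}+|q|^2q=0
\end{equation}
is the compatibility condition of the Lax pair $\e\psi_x=U_1\psi$, $\e\psi_t=U_2\psi$, where
\[
U_1=\begin{pmatrix}\eta&q\\-\bar q&-\eta\end{pmatrix},\qquad
U_2=i\eta U_1+\frac i2\begin{pmatrix}|q|^2&\e q_x\\ \e\bar q_x&-|q|^2\end{pmatrix}.
\]
The first equation is the Zakharov--Shabat (ZS) system. Its usual spectral parameter is $z=i\eta$. Thus the upper $z$-halfplane becomes $H=\{\Re\eta>0\}$, and the continuous spectrum becomes $i\R$, which we call \emph{the axis}.

Tovbis and Venakides \cite{TV} associate three objects with analytic initial data. The first is the solution $q$ of the Cauchy problem. The second is a solution $\tilde q$ defined by the leading order scattering data, which they compute by a complexified Abel transform. The third is a modulated wave $q_0$. Nonlinear steepest descent compares $\tilde q$ with $q_0$. They single out the comparison with the true solution $q$ as the essential step still missing from the theory. It is delicate because the modulation equations are elliptic, so that exponentially small changes of the data can have an effect of order one; see \cite{CM} for numerical evidence of this sensitivity. A second basic question is whether the \emph{finite-gap ansatz} of \cite{KMM} holds for all times, that is, whether the number of phases stays finite however often the solution breaks.

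For fixed analytic data, G\'erard \cite{Ge} justified the limit for a short time. The post-break asymptotics of \cite{KMM,TVZ,LM,BT} concern modified scattering data, or data such as $\operatorname{sech}x$ for which the ZS system is explicitly solvable. Square barrier data, also solvable, are treated up to a finite time in \cite{JM}. The variational problem behind the finite-gap ansatz is studied in \cite{KR}, and continuation through regular breaks in \cite{TV2}. On the side of direct scattering, exact quantization conditions along the segment carrying the eigenvalues were obtained in \cite{FK}; see the survey \cite{FHK}. Miller \cite{Mi} compared $\tilde q$ with $q$ at $t=0$. From computations with Gaussian data, Lee, Lyng and Vankova \cite{LLV} conjectured that the two have the same limit for small $t$. We know of no published proof that the limit of $q$ exists after breaking for Gaussian data.

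The goal of the present paper is to treat both questions, for all times, for the data $q(x,0,\e)=A(x)$ with
\begin{equation}\label{A}
A(x)=e^{-\nu_0x^2}\prod_{j\ge1}\Big(1+\frac{x^2}{y_j^2}\Big)^{-\nu_j}.
\end{equation}
Here $\nu_0\ge0$, $0<y_1<y_2<\cdots$, $\nu_j\ge1$ for $j\ge1$, and $\sum\nu_jy_j^{-2}<\infty$. The product may be empty, finite or infinite, but $A\not\equiv1$. The Abel transform enters through
\begin{equation}\label{zeta}
\zeta(\eta)=-\frac1\pi\int_{A(x)>\eta}\sqrt{A^2(x)-\eta^2}\,dx,\qquad s(\eta)=\frac1{\zeta'(\eta)},\qquad 0<\eta<1 .
\end{equation}

Let $\Pi$ be a monic polynomial of degree $2n$ whose roots lie off the axis and are symmetric about it. Denote by $\cM(\Pi)$ the set of solutions $Q(X,T)$ of \eqref{nls} with $\e=1$ that admit a traceless matrix polynomial $L=\eta^n\sigma_3+\cdots$ with
\[
L_X=[U_1,L],\qquad L_T=[U_2,L],\qquad L^2=\Pi I,\qquad i^{-n}L\ \text{ Hermitian on the axis}.
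\]
Here and below $\sigma_j$ are the Pauli matrices. These $Q$ are the \emph{finite-gap solutions} with spectral curve $y^2=\Pi(\eta)$. For simple roots they are the theta function solutions of genus $n-1$ \cite{Pr}. Multiple roots also allow solitons and breathers on a background of lower genus.

Let $\cR$ be the desingularized curve; it is branched at the roots of odd order. Let $\Omega_1,\Omega_2$ be the Abelian integrals on $\cR$ with imaginary periods whose only poles lie over $\eta=\infty$, with principal parts $\pm\eta$ and $\pm i\eta^2$. We normalize them to have no constant term on the sheet $y\sim\eta^n$, where the sign is $+$.

\begin{theorem}\label{main}
Let $q$ solve \eqref{nls} with initial data \eqref{A}. Every point of the $x,t$ plane has a neighborhood $\cN$, with a continuous family $\Pi_{x,t}$ of such polynomials of fixed degree, for which the following holds as $\e\to0$.
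\begin{itemize}
\item[(a)] For every $k\ge0$, $(\e\partial_x)^kq$ is bounded on $\cN$ uniformly in $\e$.
\item[(b)] If $\e_n\to0$ and $(x_n,t_n)\to(x,t)\in\cN$, the sequence $q(x_n+\e_nX,t_n+\e_nT,\e_n)$ is precompact in $C^\infty(\R^2)$, and all its limit points lie in $\cM(\Pi_{x,t})$.
\item[(c)] There is a function $h(\eta;x,t)$, holomorphic for large $\eta$ and $C^1$ in $x,t$, with $h_x=\Omega_1$ and $h_t=\Omega_2$. In particular, the Whitham equations $\partial_t\Omega_1=\partial_x\Omega_2$ hold in the sense of distributions. The function
\begin{equation}\label{mod}
(\eta-1)\cosh^2\big(s(\eta)\,\partial_\eta h\big)
\end{equation}
extends holomorphically to $H$, and its zeros of odd order are the branchpoints of $\cR(x,t)$ in $H$. The surface $\cR(x,t)$ does not depend on $\cN$ and has even genus. At $t=0$ its branchpoints are $\pm A(x)$.
\item[(d)] The local conserved densities and their fluxes converge weakly-$*$ in $L^\infty(\cN)$. Their limits $\langle\cdot\rangle$ are the coefficients of $\Omega_1$ and $\Omega_2$ at infinity:
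\[
\Omega_1=\eta-\frac{\langle|q|^2\rangle}{2\eta}+\frac{\langle\e q\bar q_x\rangle}{4\eta^2}+\cdots .
\]
\item[(e)] On the part of $\cN$ where $\cR$ has genus zero, with branchpoint $\alpha(x,t)$ in the upper $z$-halfplane, $|q|\to\Im\alpha$ and $\e q_x+2i(\Re\alpha)q\to0$ strongly in $L^2$.
\end{itemize}
\end{theorem}

The soliton ensemble $\tilde q$ of \cite{KMM} is defined for $\e=\int A\,dx/(\pi N)$, $N\in\mathbb N$. It is the reflectionless solution with eigenvalues given by $\zeta(\eta_k)=-\e(k+\frac12)$, $0\le k<N$, and with proportionality constants $(-1)^{k+1}$.

\begin{theorem}\label{ens}
For every $(x,t)\in\R^2$, the integrals $\int_{-\infty}^x|q(y,t,\e)|^2dy$ and $\int_{-\infty}^x|\tilde q(y,t,\e)|^2dy$ have the same limit.
\end{theorem}

Sections \ref{abel} and \ref{direct} show that the exact quantization function of the ZS system extends to the complex halfplane and tends to $\zeta$ there. Shifting this function by one quantum gives a difference equation with holomorphic coefficients, to which the maximum principle applies (Section \ref{diff}). Finiteness of the genus, uniqueness of the limit and the modulation equations follow in Sections \ref{genus}--\ref{whit}. Examples are given in Section \ref{ex}.

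\begin{remark}
We do not compute the phases of the finite-gap solution or a rate of convergence. Nor do we decide at which points a multiple root of $\Pi_{x,t}$ actually carries a soliton. A statement valid at every point has to allow for this, as the breathers of \cite{BT} show. Data with a nonzero initial phase are not treated.
\end{remark}

\section{The Abel transform in the complex plane}\label{abel}

Write $A=e^{-V}$. The function
\[
V'(x)=2\nu_0x+\sum_{j\geq1}\nu_j\Big(\frac1{x+iy_j}+\frac1{x-iy_j}\Big)
\]
maps the right halfplane into itself and is positive on $\R_+$. Hence $V$ is univalent there, and by the Schwarz--Pick lemma
\begin{equation}\label{SP}
|\arg V'|\le|\arg x|,\qquad |V''/V'|\le1/\Re x .
\end{equation}
On $\R_+$ the ratio $V'/x$ is nonincreasing, so $V'^2\le CV$. In the sector $|\arg x|\le\pi/8$ we have $A=O(x^{-2})$.

The image of the right halfplane under $V$ contains the slit strip $\{|\Im V|<\pi\}\setminus(-\infty,0]$. Indeed, the finite boundary values of $V$ are nonpositive or satisfy $|\Im V|\ge\pi$. Moreover $|V|\to\infty$ as $x\to\infty$. This is clear for a finite product. For an infinite one, $\Re V\to\infty$ when $|\arg x|\le\pi/4$, and $|\Im V|\to\infty$ otherwise.

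We may therefore regard $x$ as a function of $B=e^V\in\C\setminus(-\infty,1]$. Put
\[
v(B)=V'(x),\qquad G(B)=\sqrt{B-1}/v(B).
\]
The function $G$ is positive on $\R_+$ and holomorphic in $\C\setminus(-\infty,0]$. Its argument is bounded, with boundary values in $[0,\pi]$ on the upper side of the cut. By the maximum principle,
\begin{equation}\label{G}
0\le\arg G\le\arg B\qquad(\Im B>0).
\end{equation}
In particular $G$ is nondecreasing on $\R_+$.

We shall use the following consequence of the gradient estimate for harmonic functions. If $f$ is holomorphic and zero-free with bounded argument in $\C\setminus(-\infty,0]$, then $Bf'/f$ and $B^2f''/f$ are bounded for $|\arg B|\le3\pi/4$. Thus $|f(B)|\asymp|f(|B|)|$ there.

\begin{lemma}\label{s}
The functions $\zeta$ and $s$ extend holomorphically to $\C\setminus(-\infty,0]$, and:
\begin{itemize}
\item[(i)] $s\ne0$ and $|\arg s|\le\frac12|\arg\eta|$;
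\item[(ii)] $s$ is bounded in $\bar H\cap\{|\eta|\ge1\}$, and $Rs(R)\to\infty$ as $R\to+\infty$;
\item[(iii)] $s=O(\sqrt{\log(1/|\eta|)})$ and $\Im s\to0$ as $\eta\to0$ in $\bar H$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $b=1/\eta$ and $B=1+r(b-1)$. Differentiating \eqref{zeta} and changing variables gives
\begin{equation}\label{sint}
\frac\pi s=2\int_0^1\frac{G(B)}{\sqrt{b+B}}\,\frac{dr}{\sqrt{r(1-r)}} .
\end{equation}
For $\Im b>0$ we have $0\le\arg B\le\arg(b+B)\le\arg b$. By \eqref{G}, the integrand has argument in $[-\frac12\arg b,\frac12\arg b]$. This gives the continuation and (i).

For $0<b\le1$ the integral is at least $cG(1/2)$. Also, (i) implies $|\eta s'/s|\le\frac12$ on $\R_+$. This proves (ii).

Now let $b\to\infty$ in $\bar H$. We may rewrite \eqref{sint} as
\[
\frac\pi s=2\int_0^1\frac{1+O(\eta)}{v(B)}\,\frac{dr}{\sqrt{1-r^2}} .
\]
The integrand has argument in $[-\pi/4,\pi/4]$, so the range $r\ge\frac12$ gives $|s|\le C|v(b)|$. By \eqref{SP} and Harnack's inequality for $\Re x$, we have $Bv'(B)=V''/V'\to0$ as $B\to\infty$ in $\bar H$. Hence $v(b)=v(|b|)+o(1)=O(\sqrt{\log|b|})$. For the same reason, $v(b)-v(B)$ is $O(1+|\log r|)$ and tends to zero for fixed $r>0$. Also
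\[
v(b)/v(B)=r^{-1/2}G(B)/G(b)=O(r^{-1/2}).
\]
Dominated convergence gives $v(b)\big(v(b)/s-1\big)\to0$. Thus $s=v(|b|)+o(1)$, which proves (iii).
\end{proof}

Let $\theta=\eta x+i\eta^2t$. Primes on functions of $\eta$ denote $\partial_\eta$.

\begin{lemma}\label{nonres}
For each $(x_0,t_0)$ there are $\delta\in(0,\frac14)$ and arbitrarily large $R$ such that
\[
\operatorname{dist}\big(s\theta',\,i\pi(\Z+\tfrac12)\big)\ge\tfrac12\qquad\text{for }\eta\in\bar H,\ \ \big||\eta|-R\big|\le\delta,
\]
and for $(x,t)$ in a neighborhood of $(x_0,t_0)$ depending on $R$.
\end{lemma}

\begin{proof}
The derivative of $s\theta'$ is bounded for $|\eta|\ge1$. So it suffices to obtain distance at least $1$ for $\eta=Re^{i\varphi}$ and $(x,t)=(x_0,t_0)$. If $t_0=0$, this follows from $|\arg s|\le\pi/4$.

Otherwise choose $R$ with $2t_0Rs(R)\in\pi\Z$. At points where $|\Re(s\theta')|\le1$ we have $|\Im(\eta s)|\le C$, so $Rs(R)|\varphi|\le C$ by Lemma \ref{s}(i). At those points $\Im s=o(1)$ as $R\to\infty$. Since $\Re(\eta s)$ is even in $\varphi$, also
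\[
\Re(\eta s)=Rs(R)(1+O(\varphi^2))=Rs(R)+o(1).
\]
Hence $\Im(s\theta')\in\pi\Z+o(1)$ there.
\end{proof}

From now on $(x_0,t_0)$ is fixed, and $R$ and a bounded neighborhood $\cN$ are as in Lemma \ref{nonres}. The size of $R$ is fixed in Proposition \ref{bound}. The parameter $\e$ is small depending on $R$. Constants $C,c>0$ may depend on $R$, but constants $C_0$ do not.

\section{Direct scattering: the exact quantization function}\label{direct}

We recall some standard facts. The NLS flow preserves the class of functions $q$ such that $q$ and $xq$ belong to all Sobolev spaces, and $A$ is in this class. The Jost solutions $\psi_\pm$ solve both Lax equations, and
\[
\Psi=(\psi_-,\psi_+)=Me^{\theta\sigma_3/\e},\qquad M=(m_-,m_+),
\]
where $m_-\to(1,0)^T$ as $x\to-\infty$ and $m_+\to(0,1)^T$ as $x\to+\infty$. They are holomorphic in $H$ and continuous in $\bar H$. The function $a=\det\Psi$ is independent of $x,t$, and its zeros in $H$ are the eigenvalues. Since $\e\partial_x|\psi|^2=2\Re\eta\,\psi^*\sigma_3\psi$, we have $|m_\pm|\le1$, with equality on the axis.

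In the rest of this section $t=0$, so that $\psi_-(x)=\sigma_1\psi_+(-x)$.

\subsection{WKB estimates}

We use Olver's method of progressive paths \cite{Ol}. Put
\[
\kappa=\sqrt{\eta^2-A^2},\qquad e^{2\chi}=(\eta+A)/\kappa,\qquad \mu=\chi_x/(2\kappa).
\]
The substitution $\psi=e^{-\chi\sigma_1}(I-\e\mu\sigma_3\sigma_1)\phi$ turns the ZS system into
\[
\phi_x=\big(\kappa\sigma_3/\e+O(\e|\mu_x|+\e|\mu\chi_x|)\big)\phi .
\]
A path from $x_1$ to $x_2$ is \emph{progressive} if $\Re(\kappa\,dx)\ge0$ on it. Along such a path let $\Gamma=\int\kappa\,dx$ and $\cV=\sup|\mu|+\int(|d\mu|+|\mu\,d\chi|)$. If $\e\cV$ is small, Gronwall's inequality gives
\begin{equation}\label{wkb}
\psi(x_1)=e^{\Gamma/\e}e^{-\chi(x_1)\sigma_1}\big[\diag(e^{-2\Gamma/\e},1)+O(\e\cV)\big]e^{\chi(x_2)\sigma_1}\psi(x_2).
\end{equation}

For $\eta\in\bar H\setminus[0,1]$ the real line is progressive. Let $w=\int_\R(\kappa-\eta)dx$. Uniformly away from $[0,1]$, we get
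\begin{equation}\label{real}
\Psi|_{x=0}=e^{w/2\e}\big(e^{-\chi(0)\sigma_1}+O(\e)\big),\qquad a=e^{w/\e}(1+O(\e)).
\end{equation}
The function $w$ is bounded, because $|\kappa-\eta|\le A$. It is imaginary on the axis, and it is holomorphic at infinity, where $w\sim-\int A^2dx/(2\eta)$.

All derivatives of $A$ are integrable, so the substitution can be repeated any number of times. This gives the usual adiabatic estimate of the reflection: for every $k$,
\begin{equation}\label{refl}
\psi_-^*\psi_+=O\big((\e/|\eta|)^k\big)\qquad(\eta\in i\R,\ |\eta|\ge1).
\end{equation}

Next we connect $+\infty$ with a point $iy_*$, $0<y_*<y_1$, at which $A$ is much larger than $R$. Put
\[
\beta=-\arg\eta,\qquad V_0=-\log\eta,\qquad u=A/\eta=e^{V_0-V}.
\]
In the $V$-plane the turning points are $V_0+i\pi\Z$.

\begin{lemma}\label{path}
If $A(iy_*)$ is large enough, then for every $\eta\in\bar H$ with $0<|\eta|\le R+2$ there is a progressive path from $iy_*$ to $\Re x=+\infty$ with the following properties. It passes between $V_0$ and $V_0+i\pi$, $\Im x$ is bounded on it, $\kappa\to\eta$ at its end, and $\cV\le C|\eta|^{-1}\log(3R/|\eta|)$.
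\end{lemma}

\begin{proof}
Write $\kappa=\eta k$. Here $k=\sqrt{1-u^2}$ is the principal branch for $|u|<1$, continued through $\Im u<0$. Thus $\kappa\sim iA$ for large $u$. For $0<\Im V<\pi$, \eqref{G} gives
\begin{equation}\label{cone}
-\tfrac12\arg(e^V-1)\le-\arg V'\le\Im V-\tfrac12\arg(e^V-1)\le\tfrac12\Im V .
\end{equation}
Let $V_*=V(iy_*)<0$, and let $\beta_0>0$ be small. Consider the region $\Re V\ge V_*$, $\beta_0/2\le\Im V\le3\pi/4$. There the left side of \eqref{cone} is at least $-\pi/2+c$. The Schwarz--Pick lemma also gives $\Re x\ge c\max(1,|x|)$ there.

\emph{The tail.} Let $W=\log\frac{1+k}u-k$, so that $dW=k\,dV$. On the circle $|u|=1$, the function $\Re W$ decreases from $0$ as $u$ moves from $\pm1$ to $\pm i$. So a set $\{|u|\le1,\ \Re W\ge c\}$ is compact in the open unit disc.

Start at a point of the above region whose $u$ lies in such a set, and solve $dx/d\sigma=1/k$. Then
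\[
\kappa\,dx=\eta\,d\sigma,\qquad dW=V'\,d\sigma,\qquad|\arg dx|\le\pi/4 .
\]
This path is progressive and keeps $\Re x\ge c\max(1,|x|)$. By \eqref{SP}, $d\Re W\ge c|dV|$ on it. Hence $|u|\le1-c$, and $u$ decays exponentially in the arclength of the $V$-plane. In particular $\arg x\to0$. Then $k=1+O(x^{-4})$, so $\Im x$ stays bounded.

\emph{Case $\beta\le-\beta_0$.} Follow the imaginary axis down to $0$ and then $\R_+$. This path is progressive because $\kappa$ lies in the closed first quadrant.

In the other two cases, leave $V_*$ in the direction $\arg dV=\pi/4$ until $\Im V$ reaches a prescribed value, at most $\pi/2$. On this segment, as $V_*\to-\infty$,
\[
\arg\kappa=\pi/2-\Im V+o(1),\qquad -\pi/2\le-\arg V'\le\Im V-\pi/2+o(1).
\]
So $|\arg(\kappa\,dx)|\le\pi/3$ once $V_*$ is fixed sufficiently negative. We choose $\beta_0$ after $V_*$.

\emph{Case $|\beta|\le\beta_0$.} Follow the line $\Im V=\pi/2$ until $|u|=1/4$, and then take the tail. On this line $\kappa^2=\eta^2+|A|^2$, so $|\arg\kappa|\le\beta_0$. By \eqref{cone}, the line is progressive if $\beta_0$ is small.

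\emph{Case $\beta\ge\beta_0$.} Follow the line $\Im V=\beta$ towards $V_0$. There $\arg\kappa=\pi/2-\beta$, so the line is progressive by \eqref{cone}. The value $\vartheta$ of $\arg(\eta/V')$ at $V_0$ lies in $[-\pi+c,-\beta_0/2]$. By \eqref{SP}, uniformly in $\eta$,
\[
\xi:=\int_{V_0}^V\kappa\,dx=\varrho\,e^{i\vartheta}(V-V_0)^{3/2}(1+O(V-V_0)),\qquad\varrho=\varrho(\eta)>0 .
\]
Take a small circle of fixed radius about $V_0$. The line meets it at a point where $\arg\xi\approx3\pi/2+\vartheta$, so that $\Re\xi<0$. At the point of the circle with $\arg(V-V_0)=-\vartheta/3$ we have $\arg\xi\approx\vartheta/2$ and $\arg W\approx-\vartheta/2$. There $\Re\xi>0$, $|u|<1$ and $\Re W\ge c$. Join these two points by two straight segments in the $\xi$-plane, through a point of comparable modulus on $\arg\xi=\pi/2$. This detour is progressive and passes above $V_0$. Continue with the tail.

\emph{The bound on $\cV$.} We have $\mu=-V'u/(4\eta k^3)$ and $d\chi=-u\,dV/(2k^2)$, and $|k|\ge c$ on all the paths. In the first case, the part from $iy_*$ to $x=1$ contributes $O(1)$. Everywhere else $|dV'/dV|\le C$ by \eqref{SP}, or by compactness near $iy_*$. Let $l$ be the distance along the path in the $V$-plane from a point where $|u|$ is closest to $1$. Then
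\[
\min(|u|,|u|^{-1})\le Ce^{-cl},\qquad |V'|\le C(\log(3R/|\eta|)+l).
\]
Integration gives the bound.
\end{proof}

\subsection{A second fundamental solution}

Define solutions $\xi_1,\xi_2$ of the ZS system by $\xi_1(iy_*)=(e^{-i\pi/4},e^{i\pi/4})^T$ and $\xi_2(x)=\sigma_1\xi_1(-x)$. The matrix $\Xi=(\xi_1,\xi_2)$ is entire in $\eta$.

For $|\eta|<1$, apply \eqref{wkb} on $[0,iy_*]$ with $\kappa=-i\sqrt{A^2-\eta^2}$. Locally uniformly, this gives
\begin{equation}\label{Xi}
\Xi|_{x=0}=e^{J/\e}\big(\Xi^0(\eta)+O(\e)\big),\qquad J=\int_0^{y_*}\sqrt{A^2(iy)-\eta^2}\,dy .
\end{equation}
The columns of $\Xi^0$ are eigenvectors of $U_1|_{x=0}$ with different eigenvalues, so $\Xi^0$ is invertible.

\begin{theorem}\label{quant}
In the region $\eta\in\bar H$, $\frac12\e^{2/3}\le|\eta|\le R+2$, we have
\begin{equation}\label{conn}
a\,\Xi=f\,\Psi\,(I-Y\sigma_1),\qquad Y=e^{i\pi\zeta_\e/\e},
\end{equation}
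where $f,\zeta_\e$ are continuous, holomorphic in the interior, and uniformly
\[
f=e^{F/\e}(f_1+o(1)),\qquad\zeta_\e=\zeta+\e(\zeta_1+o(1)).
\]
The holomorphic functions $F,f_1,\zeta_1$ do not depend on $\e$. The functions $f_1^{\pm1}$ and $\zeta_1$ are holomorphic for $|\eta|\le R+2$. Moreover,
\begin{equation}\label{gap}
a\ne0\ \text{ for }\Re\eta\ge1,\qquad\det\Xi\ne0\ \text{ for }0\le\Re\eta\le1 .
\end{equation}
In particular, the eigenvalues in this region are exactly the solutions of $\zeta_\e\in\e\Z$ with $0<\Re\eta<1$.
\end{theorem}

\begin{proof}
Let $f=\det(\xi_1,\psi_+)$ and $f_-=\det(\xi_1,\psi_-)$. Then $a\xi_1=f\psi_--f_-\psi_+$, and by evenness $a\xi_2=f\psi_+-f_-\psi_-$. This is \eqref{conn} with $Y=f_-/f$. Since $A$ is real and $\sigma_1\overline{\xi_1(iy_*)}=\xi_1(iy_*)$, we have $f_-(\eta)=-\overline{f(\bar\eta)}$.

The normalization of $\psi_+$ persists as $\Re x\to+\infty$ with $\Im x$ bounded. So \eqref{wkb} and Lemma \ref{path} give the formula for $f$, with error $O(\e^{1/3}|\log\e|)$ and with
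\[
F=\lim_{x\to\infty}\Big(\int_{iy_*}^x\kappa\,dx-\eta x\Big),\qquad f_1=\det\big(\xi_1(iy_*),\,e^{-\chi(iy_*)\sigma_1}(0,1)^T\big).
\]
Here $\chi(iy_*)$ is close to $-i\pi/4$, so $f_1\ne0$. The function $F$ is holomorphic because all the paths pass between the same two turning points.

For $0<\eta<1$, deform the path onto the coordinate axes. This gives $\Im F=-\pi\zeta/2$. Hence $\overline{F(\bar\eta)}-F(\eta)=i\pi\zeta(\eta)$ throughout the region, and the formula for $\zeta_\e$ follows.

For real $x$ and for $x=iy$ we have, respectively,
\[
\tfrac\e2\partial_x(\psi^*\sigma_3\psi)=\Re\eta\,|\psi|^2+A\,\psi^*\sigma_1\psi,\qquad
\tfrac\e2\partial_y(\psi^*\sigma_2\psi)=-A|\psi|^2-\Re\eta\,\psi^*\sigma_1\psi .
\]
The first identity excludes decaying solutions when $\Re\eta\ge1$. Since $A(iy)\ge1$, the second shows that $\psi^*\sigma_2\psi$ is nonincreasing in $y$ when $0\le\Re\eta\le1$. At $y=0$ this quantity is therefore positive for $\xi_1$ and negative for $\xi_2$. This proves \eqref{gap}. The last statement follows by taking determinants in \eqref{conn}.
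\end{proof}

\section{A difference equation in the spectral parameter}\label{diff}

Let $\Phi(x,t,\eta)$ be the matrix solution of the Lax pair with $\Phi(0,0,\eta)=I$. We extend $\Xi$ to all $x,t$ as $\Phi\,\Xi|_{x=t=0}$. Then \eqref{conn} and \eqref{gap} hold for all $x,t$.

The matrix $\Phi$ is entire in $\eta$, has determinant $1$, and is unitary on the axis. For $(x,t)\in\cN$,
\begin{equation}\label{Phi}
\|\Phi\|\le Ce^{C|\Re\eta|/\e}\qquad(|\eta|\le R+2).
\end{equation}
Indeed, on the semicircle $|\eta|=R+2$ in $\bar H$ this follows from $\Phi=\Psi(x,t)\Psi(0,0)^{-1}$, $|m_\pm|\le1$ and \eqref{real}. The maximum principle and reflection in the axis give the rest.

For $\eta\in\bar H$ with $\e^{2/3}\le|\eta|\le R+1$, define the shifted point $\hat\eta$ by
\[
\zeta_\e(\hat\eta)=\zeta_\e(\eta)+\e,\qquad\hat\eta=\eta+\e s(\eta)(1+o(1)).
\]
To construct it, put $\hat\eta=\eta+\e s\sigma$ with $|\sigma-1|\le\frac12$. Then $\Re\hat\eta>\Re\eta$ by Lemma \ref{s}(i), and the equation reads $\sigma+o(1)=1$. Rouch\'e's theorem gives a unique root. It is continuous in $\eta$, and holomorphic in the interior.

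Now $Y(\hat\eta)=-Y(\eta)$ and $(I+Y\sigma_1)\sigma_3=\sigma_3(I-Y\sigma_1)$. So \eqref{conn} yields the key identity
\begin{equation}\label{K}
K(\eta):=\Xi(\hat\eta)\sigma_3\Xi(\eta)^{-1}=\gamma\,\Psi(\hat\eta)\sigma_3\Psi(\eta)^{-1},\qquad\gamma=\frac{f(\hat\eta)a(\eta)}{f(\eta)a(\hat\eta)} .
\end{equation}
At a pole of $K$, both $\det\Xi(\eta)$ and $a(\hat\eta)$ would vanish. By \eqref{gap} this contradicts $\Re\hat\eta>\Re\eta$. Hence \emph{$K$ is holomorphic}. Cancellation of poles by a shift is the mechanism behind the Lax pairs of discrete Riemann--Hilbert problems \cite{BB}. Here the lattice is the true ZS spectrum.

Away from $[0,1]$, the factor $\gamma$ tends to $e^{s(F-w)'}$. The determinant of $K$ does not depend on $x,t$, and by \eqref{Xi} and \eqref{real}
\begin{equation}\label{det}
-\det K\to e^{2sJ'}\quad(0<|\eta|<1),\qquad-\det K\to e^{s(2F-w)'}\quad(\eta\notin[0,1]).
\end{equation}
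At $x=t=0$, the matrix $K$ is bounded for $|\eta|\le\frac12$ by \eqref{Xi}, because $J'=O(\eta)$. It is bounded on the rest of the axis by \eqref{real}. So \eqref{Phi} gives
\begin{equation}\label{apri}
\log\|K\|\le C(1+|s|+\Re\eta/\e)\qquad\text{if }|\eta|\le\tfrac12\text{ or }\Re\eta=0 .
\end{equation}

Let $P=\Psi\diag(1,0)\Psi^{-1}$ and $D=\log\|P\|=\log(|m_-||m_+|/|a|)$. For $|\eta|\ge2$ the function $D$ is subharmonic, and
\begin{equation}\label{small}
0\le\e D\le-\e\log|a|,\qquad0\le-\e\log|m_\pm|\le-\e\log|a|\le C_0\frac{\Re\eta}{|\eta|^2}+\e .
\end{equation}

\begin{proposition}\label{bound}
If $R$ is large enough, then for $(x,t)\in\cN$ and $\eta\in\bar H$ we have $\|P\|\le C$ when $|\eta|\ge R$, and
\begin{equation}\label{Kb}
\log\|K\|\le C\sqrt{\log(3R/|\eta|)}+C\e^{1/3}/|\eta|\qquad(\e^{2/3}\le|\eta|\le R+\tfrac12).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda$ be the maximum of $D$ on the semicircle $|\eta|=R$. On the axis $D\le1$. Hence $D\le1+\Lambda$ for $|\eta|\ge R$, and $D\le1+\vartheta\Lambda$ for $|\eta|\ge R+\frac14$. Here $\vartheta<1$ is a bound for the harmonic measure of the semicircle. By \eqref{K},
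\begin{equation}\label{KM}
K=\gamma\,M(\hat\eta)\diag(\lambda,-\lambda^{-1})M(\eta)^{-1},\qquad\lambda=e^{s\theta'+o(1)} .
\end{equation}

\emph{Step 1: $P$ controls $K$.} For $2\le|\eta|\le R+1$, \eqref{KM} gives
\[
\log\|K\|\le C+D+\sum_\pm\log^+\frac{|m_\pm(\hat\eta)|}{|m_\pm(\eta)|}.
\]
We bound the last sum in the mean, in the spirit of the difference version of the lemma on the logarithmic derivative \cite{HK}.

Let $g=(\e\log|m_\pm|+\Re\eta)^+$, extended by zero across the axis. It is subharmonic and uniformly bounded for $R-1<|\eta|<R+2$. By Caccioppoli's inequality, $\nabla g$ is bounded in $L^2_{loc}$. By \eqref{small}, for large $R$ taking the positive part changes the function by at most $\e$. The sub-mean value property at $\hat\eta$ now gives
\[
\log^+\frac{|m_\pm(\hat\eta)|}{|m_\pm(\eta)|}\le C+\frac C{\e^3}\int_{|\xi|\le C\e}|g(\eta+\xi)-g(\eta)|\,d^2\xi .
\]
The right side has bounded integral over $R\le|\eta|\le R+1$.

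By \eqref{apri}, for a suitable $C$ the function $(\log\|K\|-C)^+$ also extends by zero across the axis as a subharmonic function in this annulus. Averaging it over discs of radius $\frac14$ gives $\log\|K\|\le C+\vartheta\Lambda$ on $|\eta|=R+\frac12$. Together with \eqref{apri}, Lemma \ref{s}(iii) and the maximum principle, this gives
\begin{equation}\label{K1}
\log\|K\|\le\vartheta\Lambda+C\Re\sqrt{\log(3R/\eta)}+C\e^{1/3}\Re(1/\eta)\qquad(\e^{2/3}\le|\eta|\le R+\tfrac12).
\end{equation}
It remains to bound $\Lambda$.

\emph{Step 2: $K$ controls $P$.} Suppose that $\Lambda\to\infty$ along a sequence of $(\e,x,t)$ with $\e\to0$. By \eqref{small}, $\e D\le C_0/R$ for $|\eta|\ge R/2$. With this constant, let $\eta_*$ maximize
\[
\e D-\frac{C_0}{R\delta^2}(|\eta|-R)^2\qquad\text{over }\eta\in\bar H,\ |\eta|\ge R/2 .
\]
Then $||\eta_*|-R|\le\delta$ and $D(\eta_*)\ge\Lambda$. Put $\varrho=\min(\delta,\Re\eta_*)$. By \eqref{small}, $\varrho/\e\to\infty$. Also by \eqref{small}, the subharmonic functions $g_\pm=\e\log|m_\pm|$ satisfy $|g_\pm|\le C_0\varrho/R$ in the disc $|\eta-\eta_*|\le\varrho$.

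The sum $g_++g_-$ differs from $\e D$ by a harmonic function. By maximality, the mean of each $g_\pm$ over $|\eta-\eta_*|=r$ exceeds $g_\pm(\eta_*)$ by at most $C_0r^2/R$. By Jensen's formula, the Riesz measure $\nu_\pm$ of $g_\pm$ gives mass at most $C_0r^2/R$ to the disc of radius $r\le\varrho/2$. Hence
\[
\int_{|\xi-\eta_*|\le\varrho/2}\frac{d\nu_\pm(\xi)}{|\xi-\eta_*|}\le\frac{C_0}R .
\]
Apply the Poisson--Jensen formula in the disc of radius $\varrho/2$, and use
\[
\log|\xi-\eta|-\log|\xi-\eta_*|\le|\eta-\eta_*|/|\xi-\eta_*|.
\]
This gives
\[
g_\pm(\eta)\le g_\pm(\eta_*)+C_0|\eta-\eta_*|/R\qquad(|\eta-\eta_*|\le\varrho/4).
\]
Thus $|m_\pm|\le C_0|m_\pm(\eta_*)|$ in the disc of radius $\e R$. By Cauchy's estimate and Lemma \ref{s}(ii),
\[
|m_\pm(\hat\eta_*)-m_\pm(\eta_*)|\le C_0R^{-1}|m_\pm(\eta_*)| .
\]
Substituting in \eqref{KM}, we obtain at $\eta_*$
\[
\big\|K/\gamma-(\lambda+\lambda^{-1})P+\lambda^{-1}I\big\|\le C_0R^{-1}(|\lambda|+|\lambda|^{-1})\|P\| .
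\]
Lemma \ref{nonres} gives $|\lambda|+|\lambda|^{-1}\le C_0|\lambda+\lambda^{-1}|$. We now fix $R$ so large that the error above is at most $\frac12|\lambda+\lambda^{-1}|\,\|P\|$. Then \eqref{K1} yields
\[
\Lambda\le D(\eta_*)\le C+\log^+\|K(\eta_*)\|\le C+\vartheta\Lambda ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
For fixed $\e$ there is the standard asymptotic expansion $P\sim\sum_{k\ge0}P_k\eta^{-k}$ in $\bar H$. Here $P_0=\diag(1,0)$, and $(P_k)_{12}$ equals $2^{-k}(\e\partial_x)^{k-1}q$ plus a polynomial in lower $\e$-derivatives of $q,\bar q$.

Extend $P$ to the left halfplane as $P(-\bar\eta)^*$, which has the same expansion. The jump across the axis has norm $|\psi_-^*\psi_+|/|a|$. By \eqref{refl} and Cauchy's theorem,
\begin{equation}\label{Pk}
P_k=\frac1{2\pi i}\oint_{|\eta|=2R}P\,\eta^{k-1}d\eta+o(1).
\end{equation}
So every $P_k$ is bounded, and (a) follows by induction.
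\end{proof}

\section{Finiteness of the genus}\label{genus}

The branchpoints will be among the zeros of the discriminant $\cD=(\tr K)^2-4\det K$. We must show that these do not accumulate on the axis. This rests on a Liouville type statement.

\begin{lemma}\label{liou}
Let $E(\xi)$ be an entire matrix function of exponential type with values in $SU(2)$ on $i\R$. Suppose that $\Re s>0$ and that $E(\xi+s)\sigma_3E(\xi)^{-1}$ is bounded in $H$. Then $E(\xi)=E(0)e^{\omega\xi\sigma_3}$ with $\omega\in\R$.
\end{lemma}

\begin{proof}
For a row vector $\ell$, put $(g_1,g_2)=\ell E$ and $\ell^\perp=(\ell_2,-\ell_1)^T$. By hypothesis,
\[
\ell E(\xi+s)\sigma_3E(\xi)^{-1}\ell^\perp=g_1(\xi+s)g_2(\xi)+g_2(\xi+s)g_1(\xi)
\]
is bounded in $H$.

Suppose $g_1g_2\not\equiv0$. Let $\omega_j$ be the least real number for which $g_je^{-\omega_j\xi}$ is bounded in $H$. By the factorization of bounded functions in a halfplane \cite{Le}, $r^{-1}\log|g_j(r\xi)|\to\omega_j\Re\xi$ in $L^1_{loc}(H)$ as $r\to\infty$. For subharmonic functions, such convergence implies $L^1_{loc}$ convergence of the gradients. So $(g_j'/g_j)(r\xi)\to\omega_j$ in $L^1_{loc}$, and therefore $g_j(r\xi+s)/g_j(r\xi)\to e^{\omega_js}$ in measure.

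Since $\Re s\ne0$, we have $e^{\omega_1s}+e^{\omega_2s}\ne0$. Hence $g_1g_2(r\xi)$ is bounded in measure, and $\omega_1+\omega_2\le0$. Thus $2g_1g_2=\ell E\sigma_3E^{-1}\ell^\perp$ is bounded in $H$ for every $\ell$.

It follows that $E\sigma_3E^{-1}$ is bounded in $H$. It is Hermitian on $i\R$, so it is bounded in $\C$ and constant. Then $E(0)^{-1}E$ is diagonal. Its diagonal entries are zero-free, of exponential type, and unimodular on $i\R$, which gives the claim.
\end{proof}

By (a) and \eqref{nls}, the sequence in Theorem \ref{main}(b) is precompact. We also have
\begin{equation}\label{Kx}
\e K_x=U_1(\hat\eta)K-KU_1(\eta),\qquad\e K_t=U_2(\hat\eta)K-KU_2(\eta).
\end{equation}
So, along a subsequence, $q$, $P$ and $K$ converge as functions of $X,T,\eta$. In the next proposition $Q,P,K,\cD$ denote the limits. Taking traces in \eqref{Kx} shows that $\tr K$ is Lipschitz in $x,t$, uniformly in $\e$. Hence the limit $\cD$ does not depend on $X,T$.

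\begin{proposition}\label{fg}
In the half-disc $|\eta|\le R+\frac14$, the function $\cD$ has no zeros with $\Re\eta<c$, where $c>0$ does not depend on the sequence. Let $R_1\in(R,R+\frac14)$ be such that $\cD\ne0$ for $|\eta|=R_1$. Put $\Pi=\prod(\eta-\eta_j)(\eta+\bar\eta_j)$, where $\eta_j$ are the zeros of $\cD$ with $|\eta_j|<R_1$, counted with multiplicity. Then $Q\in\cM(\Pi)$, with $L=\sqrt\Pi\,(2P-I)$ for large $\eta$.
\end{proposition}

\begin{proof}
First let $\e>0$. Take points $\eta_n\to\eta_0$ of the axis with $0<|\eta_0|<R+\frac12$, and any points of $\cN$. By \eqref{Phi}, a subsequence of $\Phi(\eta_n+\e_n\xi)e^{-\chi(0)\sigma_1}$ converges to an entire function $E(\xi)$ of type at most $C$, with values in $SU(2)$ on $i\R$. By \eqref{real} and \eqref{K}, $K(\eta_n+\e_n\xi)$ tends to a nonzero constant multiple of $E(\xi+s)\sigma_3E(\xi)^{-1}$, where $s=s(\eta_0)$. This limit is bounded in $H$ by \eqref{Kb}.

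Lemma \ref{liou} applies. It shows that, locally uniformly on this part of the axis,
\begin{equation}\label{axis}
K/\sqrt{-\det K}=\pm\,\mathcal U\diag(e^{\omega s},-e^{-\omega s})\,\mathcal U^{-1}+o(1).
\end{equation}
Here $\mathcal U$ is unitary and $\omega\in[-C,C]$. Both may depend on $\e,x,t,\eta$.

Put $Z=-(\tr K)^2/(4\det K)$, so that $\cD=-4(1+Z)\det K$. By \eqref{axis}, $Z=\sinh^2(\omega s)+o(1)$ on the axis. Since $\Re s\neq0$, the arc $\{\sinh^2(\omega s(\eta_0)):0\le\omega\le C\}$ is simple and omits $-1$. By Runge's theorem there is a polynomial $p$ with $|p|<1$ on this arc and $p(-1)=3$. The function $p(Z)$ is uniformly bounded near $\eta_0$. By the two-constants theorem, $|p(Z)|<2$ in a fixed half-disc about $\eta_0$. So $|\cD|\ge c$ there.

In this half-disc, $S=(2K-\tr K)/\sqrt\cD$ is bounded. On the axis $S-S^*=o(1)$ by \eqref{axis}. Therefore the limit of $S$ extends across the axis by Schwarz reflection, with Hermitian values on it.

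Now pass to the limit and consider the origin. By Lemma \ref{s}(iii), for small $\eta$ on the axis,
\[
\Re\sinh^2(\omega s)\ge-\sin^2(\omega\Im s)\ge-\tfrac14 .
\]
So the subharmonic function $(-\frac12-\Re Z)^+$ has zero boundary values on the axis near $0$, except possibly at $0$. By \eqref{Kb} and \eqref{det}, it is $O(|\eta|^{-1/2})$. By the Phragm\'en--Lindel\"of principle it is then $O(|\eta|)$, with uniform constants. Thus $|\cD|\ge c$ in a fixed half-disc about $0$ as well. The reflected function $S$ is $O(|\eta|^{-1/2})$, so its singularity at $0$ is removable. Compactness gives the first assertion.

The matrix $L=\sqrt{\Pi/\cD}\,(2K-\tr K)$ is holomorphic in the half-disc of radius $R_1$. If $\deg\Pi=2n$, then $i^{-n}L$ is Hermitian on the axis, and $L$ extends to the full disc.

Before the limit, \eqref{K} gives $P(\hat\eta)K=KP(\eta)$. So the limits commute, and $S=\pm(2P-I)$ near $|\eta|=R_1$. By \eqref{refl} and \eqref{Pk}, the limit $P$ is holomorphic in the whole region $|\eta|>R$, and $P(\infty)=\diag(1,0)$. Thus, for the proper choice of sign, $L$ is a polynomial with leading term $\eta^n\sigma_3$. It satisfies the Lax equations because $P$ does.
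\end{proof}

\section{Uniqueness of the limit}\label{uniq}

The Whitham equations are elliptic and the genus changes, so we do not try to deduce uniqueness from them. Instead we construct local models of $\Psi$ along one sequence $\e_n\to0$ and transfer them to all other $\e$. The point $(x,t)\in\cN$ is fixed in this section.

The first lemma is a local form of the complex WKB method for difference equations; compare \cite{FS}.

\begin{lemma}\label{dwkb}
Let holomorphic $2\times2$ matrices $K_\e(\xi)$ converge uniformly near $\xi=0$. Suppose that the limit has distinct nonzero eigenvalues $\lambda_1,\lambda_2$ at $0$. Then, in a fixed neighborhood of $0$, the equation $\mathcal X(\xi+\e)=K_\e(\xi)\mathcal X(\xi)$ has a solution $\mathcal X=G_\e e^{\mathbf h_\e/\e}$. Here $\mathbf h_\e$ is diagonal, and $\mathbf h_\e$, $G_\e^{\pm1}$ are holomorphic and uniformly bounded.
\end{lemma}

\begin{proof}
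After a constant conjugation and a fixed dilation of $\xi$ and $\e$, we may assume that $K_\e$ is as close as we wish to $\diag(\lambda_1,\lambda_2)$ for $|\xi|\le2$. The line spanned by $(1,m)^T$ is invariant if
\begin{equation}\label{ric}
m(\xi+\e)=\frac{K_{21}+K_{22}m}{K_{11}+K_{12}m}=\varkappa m+\mathcal F(\xi,m),\qquad\varkappa=\lambda_2/\lambda_1\ne0,1 .
\end{equation}

Take a triangle about $0$ inside the unit disc. Let $\mathcal B$ be the Banach algebra of holomorphic functions $g$ on it with $g'$ in the Hardy--Smirnov space $E^2$. Split the Cauchy integral of $g'$ over the three sides. By the Paley--Wiener theorem,
\[
g'(\xi)=\sum_{j=1}^3\int_{\Gamma_j}e^{\xi p}\varphi_j(p)\,dp .
\]
Here the $\Gamma_j$ are rays from $0$, and each term lies in the Hardy space of a halfplane containing the triangle. Choose the triangle so that no ray is imaginary or meets a zero of $e^p-\varkappa$.

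Divide each $\varphi_j$ by $e^{\e p}-\varkappa$ and adjust the constant of integration. This gives a right inverse of $m\mapsto m(\cdot+\e)-\varkappa m$ that is bounded on $\mathcal B$ uniformly in $\e$. The equation is satisfied wherever $\xi$ and $\xi+\e$ both lie in the triangle. On the unit ball of $\mathcal B$, the map $\mathcal F$ is small and has a small Lipschitz constant. So \eqref{ric} has a small solution, by contraction. The second column of $G_\e$ is found in the same way.

It remains to solve scalar equations $h(\xi+\e)-h(\xi)=\e g(\xi)$, for example with $g=\log(K_{11}+K_{12}m)$. Represent $g$ itself by ray integrals, and obtain $h'$ by applying the multiplier $\e p/(e^{\e p}-1)=O(1+|p|)$. The equation then holds up to a constant $O(\e)$. A bounded linear term in $h$ removes this constant, and $h$ is bounded on compact subsets of the triangle.
\end{proof}

The second lemma is of a type familiar from logarithmic limit sets of semialgebraic sets \cite{Al}.

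\begin{lemma}\label{TS}
Let $\e_n\to0$, and let $\mathbf c^{(n)}$ be countable lists of complex numbers. Suppose that $\e_n\log|p(\mathbf c^{(n)})|\to\beta_p\in[-\infty,\infty)$ for every polynomial $p$ with integer coefficients. Then there are lists $\mathbf c(\e)$, defined for all small $\e$, such that $\e\log|p(\mathbf c(\e))|\to\beta_p$ for every such $p$.
\end{lemma}

\begin{proof}
Take finitely many $p$ and rational numbers $\beta_p^-<\beta_p<\beta_p^+$, omitting the lower bound if $\beta_p=-\infty$. Consider the set of $r>1$ for which the system $r^{\beta_p^-}<|p(\mathbf c)|<r^{\beta_p^+}$ is solvable. By the Tarski--Seidenberg theorem, it is a finite union of intervals and points. It contains $e^{1/\e_n}$ for large $n$, so it contains all large $r$. A diagonal argument finishes the proof.
\end{proof}

Call a sequence of pairs $(\Psi,Y)$ with $\e\to0$ \emph{admissible} if:
\begin{enumerate}
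\item $\Psi=Me^{\theta\sigma_3/\e}$ is holomorphic in $H$, the columns $m_\pm$ of $M$ have norm at most $1$, and $a=\det\Psi$ satisfies $\e\log|a|\to\Re w$ in $L^1_{loc}(H)$;
\item in $H\cap\{|\eta|<R+\frac12\}$, the functions $Y$ and $\Theta=\Psi(I-Y\sigma_1)/a$ are holomorphic on each compact set for small $\e$, and $\e\log|Y|\to-\pi\Im\zeta$ locally uniformly.
\end{enumerate}
The true solution is admissible along every sequence, by \eqref{real} and Theorem \ref{quant}. In that case $\Theta=\Xi/f$.

\begin{proposition}\label{unique}
The functions $\e\log|m_\pm|$ converge in $L^1_{loc}(H)$, and the limits are the same for all admissible sequences.
\end{proposition}

\begin{proof}
\emph{Step 1: local models.} Choose a sequence of true solutions along which $K$, $P$ and $\e\log|m_\pm|$ converge. Call it the reference sequence. Let $\Sigma$ consist of the point $1$ and the zeros of the limit $\cD$ with $|\eta|\le R$. It is finite by Proposition \ref{fg}.

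We claim that $H\setminus\Sigma$ is covered by countably many discs $B_j$ in which, along a subsequence,
\begin{equation}\label{chart}
\Theta_j=E_j\,e^{\mathbf h_j/\e}\,C_j(Y),\qquad\e\log\|E_j^{\pm1}\|\to0\ \text{ locally uniformly}.
\end{equation}
Here $\Theta_j$ is $\Psi$ or $\Theta$, and is invertible in $B_j$. The matrix $\mathbf h_j$ is diagonal, holomorphic and independent of $\e$. The matrix $C_j$ is a Laurent polynomial of fixed degree whose coefficients depend on $\e$ and are $O(e^{C/\e})$.

For $|\eta|>R$ we have $\e\log|m_-|+\e\log|m_+|\to\Re w$ locally uniformly, since $P$ is bounded. Both limits are subharmonic, hence harmonic, and the convergence is locally uniform. So \eqref{chart} holds there with $\Theta_j=\Psi$ and $C_j=I$.

Near any other point, let $\mathcal T=\Xi$ if the point lies in $(0,1)$, and $\mathcal T=f\Psi/a$ otherwise. Then $\|\mathcal T^{\pm1}\|\le e^{C/\e}$ and $\mathcal T(\hat\eta)\sigma_3=K\mathcal T(\eta)$. Apply Lemma \ref{dwkb} in the local coordinate $\zeta_\e$. The matrix $\mathcal X^{-1}\mathcal T$ has period $2\e$ in $\zeta_\e$. So it is a holomorphic function of $Y$ in an annulus of logarithmic width $c/\e$, and it and its inverse are $O(e^{C/\e})$.

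In the middle part of the annulus, truncating the Laurent series at degree $N$ causes an error $O(e^{(C-cN)/\e})$. For large fixed $N$, this error only multiplies $G_\e$ by $I+o(1)$. Pass to a subsequence along which $\mathbf h_\e$ converges, and absorb the exponents of $f$ and $a$ into $\mathbf h_j$. This proves \eqref{chart}.

\emph{Step 2: transfer.} List the coefficients of all the $C_j$ as $\mathbf c^{(n)}$. After passing to a subsequence, Lemma \ref{TS} applies. Given any other admissible sequence, form the $C_j$ with the coefficients $\mathbf c(\e)$, and \emph{define} $E_j$ by the equality in \eqref{chart}.

Consider a nonzero Laurent polynomial $\sum p_k(\mathbf c)Y^k$, where the $p_k$ are integer polynomials. Off finitely many level curves of $\Im\zeta$,
\[
\e\log\Big|\sum p_k(\mathbf c)Y^k\Big|\to\max_k\,(\beta_{p_k}-k\pi\Im\zeta)
\]
along both sequences. For $\det C_j$ this limit is harmonic in $B_j$, by \eqref{chart} for the reference sequence. So a single term dominates throughout $B_j$. Hence the new $E_j$ is holomorphic on compact subsets of $B_j$ for small $\e$, and $\|E_j\|\le e^{C/\e}/|a|$ there.

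Now consider $\det E_j$ and the entries of
\[
E_j^{-1}E_k,\qquad M^{-1}E_j,\qquad E_j^{-1}M .
\]
Each is the product of a power of $a$, a factor $e^{g/\e}$ with $g$ independent of $\e$, and a ratio of such Laurent polynomials with denominator built from $\det C_j$, $\det C_k$ and $1-Y^2$. So $\e\log|\cdot|$ of each of them has the same limit in measure along both sequences.

\emph{Step 3: the maximum principle.} For the second sequence, the functions $\e\log\|E_j\|$ are subharmonic. They are locally bounded above, since $\e\log|a|$ is bounded in $L^1_{loc}$. Along a subsequence they converge in $L^1_{loc}$ to subharmonic functions $\Delta_j$.

We now apply Step 2 three times. For $\det E_j$ it gives $\Delta_j\ge0$. For $E_j^{-1}E_k$ it shows that the $\Delta_j$ agree on overlaps, and so define one subharmonic function $\Delta$ on $H\setminus\Sigma$. For $M^{-1}E_j$ it gives $\Delta\le-\Re w$. Here we used $\|M^{-1}\|\le2/|a|$ for the reference sequence and $\|M\|\le2$ for the second.

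The function $\Re w$ is bounded, and it vanishes on $i\R\setminus\{0\}$ and at infinity. By the maximum principle, which allows finitely many exceptional points, $\Delta=0$. Hence $\e\log\|E_j^{\pm1}\|\to0$ in measure for the second sequence too. Step 2 for $E_j^{-1}M$ now identifies the limits of $\e\log|m_\pm|$. This applies to a subsequence of every admissible sequence, so the proposition follows.
\end{proof}

\section{Modulation equations}\label{whit}

By Proposition \ref{unique} and \eqref{small}, for $\eta\in H$ with $|\eta|>R$ we have
\begin{equation}\label{h}
\e\log|\psi_\mp|\to\Re(w/2\pm h),\qquad h=\theta+O(1/\eta).
\end{equation}
The function $h$ is holomorphic for $|\eta|>R$ by reflection. Its germ at infinity does not depend on any of our choices.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Consider any limit of $K$ at the point $(x,t)$, for $R<|\eta|<R+\frac12$. The matrices $P$ form a normal family there. So locally one component of $\psi_\mp$ is comparable with $|\psi_\mp|$, and $\e$ times its logarithmic derivative tends to $w'/2\pm h'$. By \eqref{K}, the eigenvalues of the limit are $\pm\gamma\,e^{s(w'/2\pm h')}$. Thus
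\begin{equation}\label{Dh}
\cD=-4\det K\,\cosh^2(sh').
\end{equation}
By \eqref{det} and the identity theorem, $\cD$ does not depend on the subsequence. Since $\tr K$ is uniformly Lipschitz, $\cD$ is continuous in $x,t$, and the same $\cD$ arises from any sequence $(x_n,t_n)\to(x,t)$.

Choose $R_1$ as in Proposition \ref{fg} for the point $(x_0,t_0)$. Shrink $\cN$ so that the same $R_1$ works throughout $\cN$. The zeros of $\cD$ stay away from the axis, so the resulting polynomials $\Pi_{x,t}$ are continuous and of fixed degree. Proposition \ref{fg} gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
We first derive the averaging formulas, which for smooth curves go back to \cite{FFM}. Let $Q$ be a limit as in (b) at $(x,t)$. The coefficients of $L$ are bounded uniformly in $Q,X,T$. The eigenlines of $L$ define holomorphic maps $\cR\to\mathbb P^1$ of degree at most $2n$, and they are transported by the fundamental solution $\Phi_Q$ of the Lax pair.

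For an eigenvector $e$ of $L(0,0)$, consider the function on $\cR$
\[
g_N=N^{-1}\log\big(|\Phi_Q(NX,NT)e|/|e|\big).
\]
It is locally bounded, uniformly in $N$. Its Laplacian is $N^{-1}$ times a difference of two pull-backs of the Fubini--Study form, so it has mass $O(1/N)$. Near the points at infinity,
\[
g_N=\pm\Re(\eta X+i\eta^2T)+O(1/\eta),
\]
and there $g_N$ is harmonic up to a term $O(1/N)$. Every limit as $N\to\infty$ is thus harmonic with these singularities, and so equals $\Re(X\Omega_1+T\Omega_2)$. For large $\eta$ the convergence is pointwise, and by compactness it is uniform in $Q$.

The solution $\psi_-$ spans the range of $P$, which tends to the eigenline on the sheet $y\sim\eta^n$. Fix a large $N$. By (b), near $(x,t)$ and for small $\e$, the increment of $\log|\psi_-|$ over a step $\e N(X,T)$ differs from $N\Re(X\Omega_1+T\Omega_2)$ by an arbitrarily small multiple of $N$. Sum these increments and let $\e\to0$. We find that $\Re h$ is strictly differentiable at $(x,t)$, with gradient $(\Re\Omega_1,\Re\Omega_2)$. As $(x,t)$ is arbitrary, $h$ is $C^1$, with $h_x=\Omega_1$ and $h_t=\Omega_2$.

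By \eqref{det}, the limit of $\det K$ can vanish only at $\eta=1$. We have $s(1)=\sqrt{V''(0)}$, so $2sJ'=\log(1-\eta)+O(1)$ as $\eta\uparrow1$. Thus this zero is simple. By \eqref{Dh}, the function \eqref{mod} extends to $H$ and has the same zeros as $\cD$ for $|\eta|<R+\frac12$. Its zeros with $|\eta|>R$ have even order. This identifies the branchpoints, independently of $\cN$.

At $t=0$, \eqref{wkb} gives $h=\int_0^x\kappa\,dx$. So $\Omega_1=\sqrt{\eta^2-A^2(x)}$, and the branchpoints are $\pm A(x)$. The number of branchpoints in $H$ has the parity of $\frac12\deg\Pi_{x,t}$, which is constant on each $\cN$. So this number is odd everywhere, and the genus is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(d), (e)]
Let $m=P_{21}/P_{11}$ for large $\eta\in H$. The first component of $\psi_-$ satisfies
\[
\e\partial_x\log\psi_{-,1}=\eta+qm,\qquad\e\partial_t\log\psi_{-,1}=i\eta^2+\tfrac i2|q|^2+(i\eta q+\tfrac i2\e q_x)m .
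\]
By \eqref{h} and (c), the real parts converge weakly to $\Re\Omega_1$ and $\Re\Omega_2$. The coefficients of the expansions of the right sides in $1/\eta$ are the conserved densities and their fluxes. By \eqref{Pk} and the holomorphy of the limits of $P$ at infinity, the remainder after the term $\eta^{-k}$ is $O(\eta^{-k-1})+o(1)$. Comparing coefficients gives (d).

Up to constant factors and $\e$-derivatives of bounded quantities, the first three densities are $|q|^2$, $\e q\bar q_x$ and $|\e q_x|^2-|q|^4$. The second flux is $2|\e q_x|^2-|q|^4$.

In genus zero, $\Omega_1$ and $\Omega_2$ are those of the plane wave with amplitude $\Im\alpha$ and wave number $-2\Re\alpha$. So the weak limits of $|q|^2$, $\e q\bar q_x$, $|q|^4$ and $|\e q_x|^2$ are their values for this plane wave. Hence the nonnegative functions $(|q|^2-(\Im\alpha)^2)^2$ and $|\e q_x+2i(\Re\alpha)q|^2$ tend weakly to zero on the genus zero set. This proves (e).
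\end{proof}

\begin{proof}[Proof of Theorem \ref{ens}]
For the ensemble, $a=\prod(\eta-\eta_k)/(\eta+\eta_k)$, and $\e\sum\delta_{\eta_k}\to d\zeta$ on $[0,1]$. Expansion at infinity verifies the identity
\[
\frac1\pi\int_0^A\log\frac{\eta-r}{\eta+r}\,\frac{r\,dr}{\sqrt{A^2-r^2}}=\sqrt{\eta^2-A^2}-\eta .
\]
Integrating it in $x$, we get $\e\log|a|\to\Re w$ in $L^1_{loc}$ and $\int|\tilde q|^2dx=4\e\sum\eta_k\to\int A^2dx$.

Take $Y=-ie^{i\pi\zeta/\e}$. Then $Y(\eta_k)=(-1)^{k+1}$, so $\Psi(I-Y\sigma_1)$ vanishes at every $\eta_k$. Thus the ensemble is admissible, and the limits of $\e\log|m_\pm|$ are the same for $q$ and $\tilde q$.

For either solution, $g_\pm=-\e\log|m_\pm|$ is nonnegative, superharmonic and zero on the axis. So
\[
I_\pm(r)=\frac{4r}\pi\int_{-\pi/2}^{\pi/2}g_\pm(re^{i\varphi})\cos\varphi\,d\varphi
\]
is a nonnegative concave function of $r^2$, and hence is nondecreasing. Its limit as $r\to\infty$ is the mass on the half-line $\pm(y-x)>0$.

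Let $I_\pm^0$ be the same means for the limit functions. The lower limit of each mass, as $\e\to0$, is then at least $I_\pm^0(\infty)$. By \eqref{h}, $I_+^0(\infty)+I_-^0(\infty)=\int A^2dx$, which is the limit of the total mass. So each mass converges to $I_\pm^0(\infty)$.
\end{proof}

\section{Examples}\label{ex}

\subsection{Gaussian data}

For $A=e^{-x^2}$ the product in \eqref{A} is empty, and $G=\frac12\sqrt{(B-1)/\log B}$. The proof of Lemma \ref{s} gives $s=2\sqrt{\log(1/|\eta|)}+o(1)$ as $\eta\to0$, so the step function is unbounded at the origin. Theorem \ref{ens} proves, for the mass density, the conjecture of \cite{LLV} in the case studied there, and does so for all times.

\subsection{Powers of the hyperbolic secant}

The data $A=\operatorname{sech}^\nu x$, $\nu\ge1$, correspond to $y_j=\pi(j-\frac12)$ and $\nu_j=\nu$. For $\nu=1$, \eqref{sint} gives $s\equiv1$. At $t=0$ the function \eqref{mod} then equals $(\eta^2\cosh^2x-1)/(\eta+1)$. Its only zero in $H$ is $\eta=A(x)$, in agreement with Theorem \ref{main}(c).

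\subsection{Algebraic decay and products}

For $A=(1+x^2)^{-1}$ we have $G=B/2$, and $s\to0$ at the origin. The class \eqref{A} is closed under products and dilations. It contains $1/E(ix)$ for every nonconstant even entire function $E$ of the Laguerre--P\'olya class with $E(0)=1$. Examples are $x/\sinh x$, $1/I_0(x)$ and $e^{-x^2}\operatorname{sech}x$.

\end{document}
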